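# The Lavrentiev phenomenon for convex integrals of the gradient: the sharp vectorial threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For scalar functions, the integral $\int_\Omega f(\nabla u)$ has no Lavrentiev gap under very weak assumptions on $f$. For vector-valued maps and convex $f$ the question has been open. We show that the gap occurs in every dimension $N\ge3$, with a smooth strictly convex integrand, polynomial boundary data and a smooth domain diffeomorphic to a ball. Examples of $(p,q)$-growth exist exactly when $1/p-1/q>1/(N-1)$. We also show that test functions need not be dense in vectorial Orlicz–Sobolev spaces with an $x$-independent Young function.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a bounded Lipschitz domain, and let
$$F(u)=\int_\Omega f(\nabla u),\qquad u:\Omega\to\mathbb R^m .$$
The *Lavrentiev phenomenon* occurs if, for some Lipschitz boundary datum, the infimum of $F$ over Sobolev maps is smaller than its infimum over Lipschitz maps.

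For $m=1$ it does not occur when $f$ is finite and convex [DT, BMT]. Bousquet [Bo] extended this to integrands $f(u,\nabla u)$ convex in the gradient. Bertin and Treu [BT] treated a large class of nonconvex, discontinuous and unbounded $f(\nabla u)$. The known examples of the phenomenon use either dependence on $x$ [Z, ELM, BDS] or, for maps, nonconvexity, as in cavitation [Ba].

This leaves a basic question: **do convexity and autonomy exclude the phenomenon for vector-valued maps?** To my knowledge, the best result is that of Koch, Ruf and Schäffner. Consider the growth condition
$$|\xi|^p\le f(\xi)\le C(1+|\xi|^q),\qquad 1\le p<q<\infty. \tag{1}$$

**Theorem** ([KRS, Section 2]). *Let $N\ge2$, let $f$ be convex and satisfy (1), let $\varphi$ be Lipschitz, and assume*
$$\frac1p-\frac1q\le\frac1{N-1}. \tag{2}$$
*Then every $u\in\varphi+W_0^{1,p}(\Omega;\mathbb R^m)$ is the limit, in $W^{1,p}$ and in energy, of maps in $\varphi+C_c^\infty(\Omega;\mathbb R^m)$.*

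If $N=2$ or $p>N-1$, they need no upper growth bound. They explicitly leave open whether any restriction is needed in general. We show that (2) cannot be weakened at all, by constructing examples with
$$\inf_{\varphi+W^{1,p}_0(\Omega;\mathbb R^m)}F\;<\;\inf_{\varphi+W^{1,q}_0(\Omega;\mathbb R^m)}F . \tag{3}$$
The class on the right contains all Lipschitz competitors.

**Theorem 1.** *Let $N\ge3$ and $m\ge4(N-1)$. There is a bounded $C^\infty$ domain $\Omega\subset\mathbb R^N$, diffeomorphic to a ball, with the following property. Whenever $1\le p<q<\infty$ and (2) fails, there is a strictly convex $f\in C^\infty(\mathbb R^{m\times N})$ satisfying (1) such that:*

*(a) inequality (3) holds for some polynomial map $\varphi$;*

*(b) there is $v\in W^{1,p}_0$ with $F(v)<\infty$ such that $F(w_k)\to\infty$ for every sequence $w_k\in W^{1,q}_0$ converging to $v$ in $L^1$.*

Thus, for these $N$ and $m$, **condition (2) is necessary and sufficient** for the absence of the Lavrentiev phenomenon in the class of convex integrands satisfying (1). Taking $p>1$ shows that the vectorial analogues of [BT, Theorems 4.3 and 4.4] fail even for smooth convex integrands.

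For some exponents, three components suffice.

**Theorem 2.** *Let $N\ge4$, $m\ge3$, $1\le p<(N-1)/2$ and $N-1<q<\infty$. Then (3) holds for some bounded Lipschitz domain, some smooth strictly convex $f$ satisfying (1), and some polynomial $\varphi$.*

These integrands are not even. A different construction gives even ones.

**Theorem 3.** *Let $N\ge4$, $m=2(N-1)$, $\gamma\in\{\frac12,1\}$ and $D=2+\gamma(N-3)$. There are a linear map $A:\mathbb R^{m\times N}\to\mathbb C$ and a bounded domain $\Omega$, real analytic if $\gamma=\frac12$ and Lipschitz if $\gamma=1$, with the following property. Suppose that, for some integer $k$ with $2\le k<D$,*
$$1\le p<\frac D{D+1-k},\qquad \frac D{D-k}<q<\infty .$$
*Then $C_c^\infty(\Omega;\mathbb R^m)$ is not dense in $\{v\in W_0^{1,p}:A\nabla v\in L^q\}$ for the norm $\|\nabla v\|_p+\|A\nabla v\|_q$. Moreover, (3) holds for $f(\xi)=|\xi|^p+L|A\xi|^q$ with $L$ large and a smooth $\varphi$.*

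So Gossez's density theorem [G], which extends to scalar anisotropic Orlicz–Sobolev spaces [BC], does not extend to vectorial ones. The choice $N=6$, $\gamma=\frac12$, $k=3$ gives a gap for the convex polynomial $|\xi|^2+L|A\xi|^8$.

I do not settle the least possible number of components. In particular, the cases $m=2$ and $N=m=3$ remain open. So does the case $p=N-1$ with faster than polynomial growth.

**Idea of the construction.** The horizontal slices of the domain are, near the vertical axis, half-spaces that rotate with the height. A constraint $\partial_tU=0$ forces $U$ to vanish on every slice whose boundary is not parallel to $t$. Hence $\operatorname{div}U$ is a source available only at prescribed heights. Another component carries this source vertically, and the twisting boundary lets it through only in a prescribed cone. In this way an autonomous integrand imitates an $x$-dependent one.

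Detecting a gap by a divergence-free field is Zhikov's method [Z]. The conical geometry in Theorem 2 comes from his checkerboard example (see also [ELM, BDS]). The twisting boundary was suggested by the worm domain of Diederich and Fornæss [DF].

## 2. A criterion for the gap

We write $q'=q/(q-1)$, and $\varrho_\varepsilon$ is a standard mollifier. We define a matrix field $\sigma$ by writing out $\sigma:\nabla u$, and a set of matrices by conditions on the entries of $\nabla u$. The field $\sigma$ is *divergence free in $\Omega$* if $\int\sigma:\nabla w=0$ for all $w\in C_c^\infty(\Omega;\mathbb R^m)$. Supports of homogeneous functions are taken with the origin removed.

We use two standard facts.

- **(F1)** If $v\in W^{1,p}(\mathbb R^N)$ vanishes a.e. outside the Lipschitz domain $\Omega$, then $v\in W_0^{1,p}(\Omega)$.
- **(F2)** Let $r$ be the distance to a proper linear subspace. If $g$ is locally Lipschitz on $\{r>0\}$ and $|g|/r+|\nabla g|\in L^p_{\rm loc}(\mathbb R^N)$, then $g\in W^{1,p}_{\rm loc}(\mathbb R^N)$. This follows by cutting off near the subspace.

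**Lemma 4.** *Let $\Omega$ be a bounded Lipschitz domain, let $1\le p<q<\infty$, and let $\mathcal K\subset\mathbb R^{m\times N}$ be a closed convex cone. Put $d=\operatorname{dist}(\cdot,\mathcal K)$. Assume:*

*(i) $\sigma\in L^{q'}(\Omega)$ is divergence free in $\Omega$, and a.e. in $\Omega$ we have $\sigma:\xi\le0$ for all $\xi\in\mathcal K$.*

*(ii) $u^*\in W^{1,p}_{\rm loc}(\mathbb R^N;\mathbb R^m)$ satisfies $\nabla u^*\in\mathcal K$ a.e. For some $\chi\in C^\infty(\mathbb R^N;[0,1])$, the map $v=\chi u^*$ vanishes a.e. outside $\Omega$, and $G=u^*\otimes\nabla\chi\in L^q(\mathbb R^N)$.*

*(iii) The maps $\varphi_\varepsilon=\varrho_\varepsilon*((1-\chi)u^*)$ satisfy $\liminf_{\varepsilon\to0}\int_\Omega\sigma:\nabla\varphi_\varepsilon>0$.*

*Then (3) holds for a polynomial $\varphi$ and a smooth strictly convex $f$ satisfying (1). Moreover $f\ge d^q$ and $F(v)<\infty$.*

*Proof.* By (i), $\sigma:\xi\le|\sigma|\,d(\xi)$ for every matrix $\xi$. So for $\varphi\in W^{1,q}$ and $u\in\varphi+W_0^{1,q}$,
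$$\|d(\nabla u)\|_q\ \ge\ a(\varphi):=\|\sigma\|_{q'}^{-1}\int_\Omega\sigma:\nabla\varphi. \tag{4}$$
On the other hand, $v\in W_0^{1,p}$ by (F1), and
$$\nabla(\varphi_\varepsilon+v)=\Big[\chi\nabla u^*+\varrho_\varepsilon*\big((1-\chi)\nabla u^*\big)\Big]+G-\varrho_\varepsilon*G .$$
The bracket takes values in $\mathcal K$, so $\|d(\nabla\varphi_\varepsilon+\nabla v)\|_q\to0$. By (iii),
$$\|d(\nabla\varphi+\nabla v)\|_q<a(\varphi)$$
for $\varphi=\varphi_\varepsilon$ with $\varepsilon$ small. Both sides are continuous in $\varphi\in W^{1,q}(\Omega)$, so we may take $\varphi$ polynomial.

Let $\Phi$ be the convolution of the convex function $d^q$ with an even mollifier of radius $\kappa$. Then $\Phi$ is smooth and convex, and $d^q\le\Phi\le(d+\kappa)^q$. For small $\kappa$ we have $\int_\Omega\Phi(\nabla\varphi+\nabla v)<a(\varphi)^q$. Set
$$f(\xi)=(1+|\xi|^2)^{p/2}+L\,\Phi(\xi).$$
For large $L\ge1$ we get $F(\varphi+v)<L\,a(\varphi)^q$, whereas (4) gives $F\ge L\,a(\varphi)^q$ on $\varphi+W^{1,q}_0$. Finally, $d(\nabla v)\le|G|$, so $F(v)<\infty$. ∎

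The hypotheses persist when zero components are added to $u^*$ and $\sigma$. It therefore suffices to prove Theorems 1 and 2 for the smallest stated $m$.

## 3. Proof of Theorem 1

Put $n=N-1\ge2$. Write points as $(x,s)\in\mathbb R^n\times\mathbb R$, with $x=(x_1,\bar x)$.

### 3.1 The domain

Choose a smooth angle function $\vartheta:\mathbb R\to\mathbb R$ as in the table, with $\vartheta'\neq0$ in the interior of each interval where it is not constant.

| $s$ | $(-\infty,-2]$ | $[-2,-1]$ | $[-1,1]$ | $[1,2]$ | $[2,3]$ | $[3,4]$ | $[4,\infty)$ |
|---|---|---|---|---|---|---|---|
| $\vartheta$ | $-40^\circ$ | $\searrow-60^\circ$ | $\nearrow100^\circ$ | $100^\circ$ | $\nearrow150^\circ$ | $\searrow130^\circ$ | $130^\circ$ |

On $I_0=(1,2)$, $I_1=(4,5)$ and $I_2=(-3,-2)$ it takes the values $\vartheta_0=100^\circ$, $\vartheta_1=130^\circ$ and $\vartheta_2=-40^\circ$. Let $I\subset(-1,1)$ be the interval on which $-15^\circ<\vartheta<-5^\circ$. Put
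$$\nu(s)=(\cos\vartheta(s),\sin\vartheta(s),\nu''(s)),\qquad \nu''\in C_c^\infty\big((\sup I,1);\mathbb R^{n-2}\big).$$

We choose $\nu''$ and a finite set $\mathcal C_0\subset(\sup I,1)$ so that
$$Q:=\{x\ne0:\ x\cdot\nu(c)\ge0\ \text{ for all }c\in\mathcal C_0\}\subset\{x_1>0,\ x_2>0\}. \tag{5}$$
To do so, take a basis of $\mathbb R^n$ consisting of vectors close to $e_1$, in which $e_1$ has positive coordinates. Take a similar basis for $e_2$. After a small perturbation and normalization, the projections of these $2n$ vectors to the $(x_1,x_2)$-plane are unit vectors with distinct polar angles in $(-5^\circ,100^\circ)$. Each angle equals $\vartheta(c)$ for one $c\in(\sup I,1)$. These points form $\mathcal C_0$, and we choose $\nu''$ so that the $\nu(c)$ are the given vectors.

Put also $\mathcal C_1=\{3\}$ and $\mathcal C_2=\{-1\}$, and note that
$$2x\cdot\nu(3)=x_2-\sqrt3\,x_1,\qquad 2x\cdot\nu(-1)=x_1-\sqrt3\,x_2. \tag{6}$$

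Let $M=\{(x,s):x\cdot\nu(s)>0\}$. We take a smooth bounded domain $\Omega$, diffeomorphic to a ball, with
$$M\cap\{|x|<1,\ |s|<6\}\subset\Omega\subset M. \tag{7}$$
For instance, let $\Theta$ be smooth and convex, zero on $(-\infty,0]$, with $\Theta(1)=1$. Let $R(s)\in SO(n)$ be a smooth path with $R(s)e_1=\nu(s)/|\nu(s)|$. Let $\Omega$ be the image of the smooth convex domain
$$\{\Theta(1-y_1)+\Theta(|y|^2+s^2-37)<1\}$$
under $(y,s)\mapsto(R(s)y,s)$. This domain does not depend on $p$ or $q$.

### 3.2 Parameters and the cone

Since (2) fails, $n/q<n/p-1$. We can therefore fix $\alpha$ and $\beta$ with
$$\frac nq<\alpha<\min\Big\{\frac np-1,\ 1+\frac{n-1}q\Big\},\qquad n-\alpha<\beta<\frac n{q'}. \tag{8}$$
In particular $0<\alpha<n-1$ and $1<\beta<n$. Fix $\lambda\in(3,4)$ so close to $3$ that
$$1<b:=\lambda^{(n-\alpha)/2}<3^{\beta/2}. \tag{9}$$

For $j=0,1,2$, let $\nu_j$ be the value of $\nu$ on $I_j$, and let $t_j=(-\sin\vartheta_j,\cos\vartheta_j,0,\dots,0)\in\mathbb R^n$. Then $t_j\perp\nu_j$. Let $P_j$ be the orthogonal projection of $\mathbb R^n$ onto $t_j^\perp$.

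Our maps have $m=4n$ components:
$$u=(X,U_0,V_0,U_1,V_1,U_2,V_2),\qquad X\in\mathbb R^n,\quad U_j\in t_j^\perp,\quad V_j\in\mathbb R .$$
Define linear functions $\mu_1,\mu_2,\delta_0,\delta_1,\delta_2$ of $\nabla u$ by
$$\partial_1X_1=b\mu_1-\mu_2,\qquad \sum_{i=2}^n\partial_iX_i=b\mu_2-\mu_1,\qquad \delta_j=\operatorname{div}_xU_j+\partial_sV_j. \tag{10}$$
The first two equations determine $\mu_1,\mu_2$ because $b>1$. Let $\mathcal K$ be the closed convex cone given by
$$0\le\mu_1\le\delta_1,\qquad 0\le\mu_2\le\delta_2,\qquad |\nabla_xX|\le\delta_0,\qquad \partial_{t_j}U_j=0\quad(j=0,1,2).$$

### 3.3 The divergence-free field

For $c\in\mathcal C_j$, let $J_c$ be the open half-line with endpoint $c$ that contains $I$. Its closure is disjoint from the closed interval on which $\vartheta\equiv\vartheta_j$. Put
$$\tau_c(x)=\min\{x\cdot\nu(c),0\}^2\,|x|^{-\beta-2}.$$
This function is $C^1$ away from the origin and homogeneous of degree $-\beta$.

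**Lemma 5.** *For each $c\in\mathcal C_j$ there is a vector field $\Sigma_c$ such that*
$$\sigma_c:\nabla u=\mathbf 1_{J_c}(s)\big(\tau_c\,\delta_j-\Sigma_c\cdot\partial_{t_j}U_j\big)$$
*defines a field $\sigma_c\in L^{q'}(\Omega)$ that is divergence free in $\Omega$ and continuous on $\Omega\cap\{s\in I\}$.*

*Proof.* Write $t=t_j$, $P=P_j$ and $\ell(s)=t\cdot\nu(s)=\sin(\vartheta(s)-\vartheta_j)$. The five critical values of $\vartheta$ are distinct modulo $180^\circ$. Hence $\ell$ has finitely many zeros in $\overline{J_c}$, all simple. None lies in $I$.

Let $s\in J_c$ with $\ell(s)\neq0$, and put $\varsigma=\operatorname{sign}\ell(s)$. For $x$ in the half-space $\{x\cdot\nu(s)>0\}$ define
$$T(x,s)=-\varsigma\int_0^\infty\tau_c(x+r\varsigma t)\,dr,\qquad \Sigma_c=\nabla_xT .$$
The ray of integration stays in the half-space, and $\beta>1$. So $T$ is $C^1$ in $x$ and $\partial_tT=\tau_c$. Since $\varsigma$ is constant on $I$, the continuity assertion follows.

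*Integrability.* We have $\tau_c\in L^{q'}(\Omega)$ because $\beta q'<n$. Let $h=\min_{r\ge0}|x+r\varsigma t|$, attained at $r_0$. Since $|x+r\varsigma t|^2\ge h^2+(r-r_0)^2$, we get $|\Sigma_c|\le Ch^{-\beta}$.

If $\varsigma\,x\cdot t\ge0$, then $h=|x|$. Otherwise $h=|Px|$, and
$$0<x\cdot\nu(s)=Px\cdot\nu(s)-|x\cdot t|\,|\ell(s)| .$$
As $\Omega$ is bounded, this gives $|x\cdot t|\le C(|Px|/|\ell(s)|)^\theta$ in $\Omega$, for any $\theta\in(0,1)$. Choose such a $\theta$ with $\theta>\beta q'-(n-1)$. Then
$$\int_{\Omega\cap\{s\in J_c\}}|\Sigma_c|^{q'}\le C+C\int_{J_c\cap(-C,C)}|\ell(s)|^{-\theta}ds\int_{\{y\in t^\perp:\,|y|<C\}}|y|^{\theta-\beta q'}dy<\infty .$$

*Divergence.* Let $u\in C_c^\infty(\Omega;\mathbb R^m)$. For a.e. $s\in J_c$, integration by parts gives
$$\int\tau_c\operatorname{div}_xU_j\,dx=-\int T\,\partial_t\operatorname{div}_xU_j\,dx=\int\Sigma_c\cdot\partial_tU_j\,dx .$$
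Also $\int_{J_c}\partial_sV_j\,ds=\pm V_j(x,c)$. This vanishes when $\tau_c(x)\neq0$, because then $(x,c)\notin\Omega$. Hence $\int\sigma_c:\nabla u=0$. ∎

Next we define a field acting on $X$. By (5), there is a smooth $0$-homogeneous function $\zeta$, supported in $\{x_1>0,\ x_2>0\}$, that equals $1$ on an open cone $O\supset Q$. Put $\Psi_i=\zeta\,x_i^{1-\beta}/(1-\beta)$ for $i=1,2$, and
$$S:\nabla_xX=\partial_2\Psi_2\,\partial_1X_1-\partial_1\Psi_2\,\partial_2X_1+\sum_{i=2}^n\big(\partial_1\Psi_1\,\partial_iX_i-\partial_i\Psi_1\,\partial_1X_i\big).$$
The field $S$ is smooth and divergence free in $\mathbb R^n\setminus\{0\}$, and homogeneous of degree $-\beta$. On $O$, (10) gives
$$S:\nabla_xX=k_1\mu_1+k_2\mu_2,\qquad k_1=bx_2^{-\beta}-x_1^{-\beta},\quad k_2=bx_1^{-\beta}-x_2^{-\beta}. \tag{11}$$

Let $\tau^j=\sum_{c\in\mathcal C_j}\tau_c$. By (6) and (9),
$$k_j<0\quad\text{at every point of }\overline O\setminus\{0\}\text{ where }\tau^j=0\qquad(j=1,2). \tag{12}$$
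Moreover $\tau^0>0$ outside $O\cup\{0\}$. By compactness and homogeneity, there is $\Lambda>0$ such that $k_j\le\Lambda\tau^j$ on $O$ for $j=1,2$, and $|S|\le\Lambda\tau^0$ outside $O$. Therefore, for every $x\neq0$ and every $\nabla u\in\mathcal K$,
$$S:\nabla_xX\le\Lambda\sum_{j=0}^2\tau^j\delta_j. \tag{13}$$

Define
$$\sigma:\nabla u=\mathbf 1_I(s)\,S:\nabla_xX-\Lambda\sum_{j=0}^2\sum_{c\in\mathcal C_j}\sigma_c:\nabla u .$$
This field belongs to $L^{q'}(\Omega)$. It is divergence free in $\Omega$, because $\Omega$ does not meet the axis $\{x=0\}$. On $\mathcal K$ we have $\sigma_c:\nabla u=\mathbf 1_{J_c}\tau_c\delta_j\ge0$, and each $J_c$ contains $I$. So (13) proves hypothesis (i) of Lemma 4.

### 3.4 The singular map

Let $H_j$ be the smallest closed interval containing $I\cup I_j$, and consider the open cones
$$\Gamma_j=\{x:\ x\cdot\nu(s)>0\ \text{ for all }s\in H_j\}.$$
Since $\mathcal C_j\subset H_j$,
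$$\tau^j=0\ \text{ on }\Gamma_j,\qquad \Gamma_0\subset O. \tag{14}$$
The ranges of $\vartheta$ on $H_0,H_1,H_2$ are $[-15^\circ,100^\circ]$, $[-15^\circ,150^\circ]$ and $[-60^\circ,-5^\circ]$. Hence $\Gamma_0,\Gamma_1,\Gamma_2$ meet the $(x_1,x_2)$-plane in the sectors with polar angles in $(10^\circ,75^\circ)$, $(60^\circ,75^\circ)$ and $(-95^\circ,30^\circ)$. As $3<\lambda<4$,
$$a_1=(1,\sqrt\lambda,0,\dots,0)\in\Gamma_1,\qquad a_2=(\sqrt\lambda,1,0,\dots,0)\in\Gamma_2,\qquad [a_1,a_2]\subset\Gamma_0 .$$

Let $g_1\ge0$ be a nonzero smooth function on $\mathbb R^n\setminus\{0\}$, homogeneous of degree $-\alpha$ and supported in a narrow cone around $a_1$. Put
$$g_2(x)=b\lambda^{-1}g_1(x_1/\lambda,\bar x).$$
Homogeneity and $b^2=\lambda^{n-\alpha}$ give $b\,g_2(x)=\lambda^{n-1}g_1(x_1,\lambda\bar x)$. Define $Z=(Z_1,\bar Z)$ by
$$Z_1=b\,x_1\int_{1/\lambda}^1g_1(rx_1,\bar x)\,dr,\qquad \bar Z=\bar x\int_1^\lambda r^{n-2}g_1(x_1,r\bar x)\,dr .$$
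This map is smooth away from $0$ and homogeneous of degree $1-\alpha$. Differentiating under the integral,
$$\partial_1Z_1=b\big[r\,g_1(rx_1,\bar x)\big]_{r=1/\lambda}^{r=1}=bg_1-g_2,$$
$$\operatorname{div}_{\bar x}\bar Z=\big[r^{n-1}g_1(x_1,r\bar x)\big]_{r=1}^{r=\lambda}=bg_2-g_1 .$$
Thus $\mu_j(\nabla Z)=g_j$ for $j=1,2$.

The support of $g_2$ is close to the ray through $a_2$, and that of $Z$ is close to the cone over $[a_1,a_2]$. Taking the support of $g_1$ narrow enough, we get $\operatorname{supp}g_j\subset\Gamma_j$ for $j=1,2$ and $\operatorname{supp}Z\subset\Gamma_0$. Choose also a smooth function $g_0\ge|\nabla Z|$, homogeneous of degree $-\alpha$ and supported in $\Gamma_0$. By (11), (12) and (14),
$$E:=-S:\nabla Z=-(k_1g_1+k_2g_2)\ge0,\qquad E\not\equiv0. \tag{15}$$
The function $E$ is homogeneous of degree $-\alpha-\beta<-n$.

Take nonnegative $\omega\in C_c^\infty(I)$ and $\omega_j\in C_c^\infty(I_j)$, each with integral $1$. For a large constant $K$, define $u^*$ by
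$$X=\omega(s)Z(x),\qquad V_j=g_j(x)\int_{-\infty}^s(\omega-\omega_j),\qquad U_j=K\omega_j(s)\frac{(x\cdot\nu_j)_+}{|P_jx|^{1+\alpha}}\,P_jx .$$
Let $\chi=\chi(x)\in C_c^\infty(B_1;[0,1])$ equal $1$ on $B_{1/2}$. We check hypothesis (ii).

*Support.* The components $X$, $V_j$ and $U_j$ vanish outside $\Gamma_0\times I$, $\Gamma_j\times H_j$ and $\{x\cdot\nu_j>0\}\times I_j$, respectively. These sets lie in $M\cap\{|s|<6\}$. By (7), $\chi u^*$ vanishes outside $\Omega$.

*Integrability.* For $|x|\le R$ we have
$$\frac{|X|+|V_j|}{|x|}+|\nabla X|+|\nabla V_j|\le C_R|x|^{-\alpha-1},\qquad \frac{|U_j|}{|P_jx|}+|\nabla U_j|\le C_R|P_jx|^{-\alpha}.$$
By (8), $(\alpha+1)p<n$, and hence $\alpha p<n-1$. So $u^*\in W^{1,p}_{\rm loc}$ by (F2). On $\operatorname{supp}\nabla\chi$, the components $X$ and $V_j$ are bounded, while $|U_j|\le C|P_jx|^{1-\alpha}$. Since $(\alpha-1)q<n-1$, we get $u^*\otimes\nabla\chi\in L^q$.

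*The constraint.* The map $U_j$ depends on $x$ only through $P_jx$, so $\partial_{t_j}U_j=0$. Euler's identity in $t_j^\perp$ gives
$$\operatorname{div}_xU_j=K(n-1-\alpha)\,\omega_j\,\frac{(x\cdot\nu_j)_+}{|P_jx|^{1+\alpha}}\ \ge\ \omega_jg_j$$
for large $K$, because $x\cdot\nu_j/|x|$ has a positive lower bound on $\operatorname{supp}g_j$. Therefore
$$\delta_j\ge\omega_jg_j+(\omega-\omega_j)g_j=\omega g_j .$$
Since $\mu_1=\omega g_1$, $\mu_2=\omega g_2$ and $|\nabla_xX|\le\omega g_0$, we conclude that $\nabla u^*\in\mathcal K$ a.e.

### 3.5 Proof of (a)

It remains to check (iii). For small $\varepsilon$, the $U_j$-component of $\varphi_\varepsilon$ is supported in $\{s\in I_j\}$, and $I_j$ misses $J_c$ for $c\in\mathcal C_j$. The $V_j$-component is supported in $\{x\in\Gamma_j\}$, where $\tau_c=0$. Hence $\sigma_c:\nabla\varphi_\varepsilon=0$ for all $c$. Since $(1-\chi)Z$ is smooth,
$$\lim_{\varepsilon\to0}\int_\Omega\sigma:\nabla\varphi_\varepsilon=\int_I\omega(s)\int_{\Omega_s}S:\nabla\big((1-\chi)Z\big)\,dx\,ds,$$
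where $\Omega_s=\{x:(x,s)\in\Omega\}$.

The inner integrand is the divergence of the smooth field $(1-\chi)S^{T}Z=O(|x|^{1-\alpha-\beta})$. As $\alpha+\beta>n$, its integral over $\mathbb R^n$ is zero. Outside $\Omega_s$ it equals $-E$, because $\Gamma_0\cap B_1\subset\Omega_s$ for $s\in I$. The limit is therefore
$$\int_I\omega(s)\int_{\mathbb R^n\setminus\Omega_s}E\,dx\,ds .$$
This is positive by (15), since $\Omega$ is bounded. Lemma 4 now gives $f$ and proves (a).

### 3.6 Proof of (b)

Let $v=\chi u^*$, so that $F(v)<\infty$. Suppose that $w_k\in W_0^{1,q}$ converge to $v$ in $L^1$ and that $F(w_k)$ is bounded along a subsequence. Along it, $\|d(\nabla w_k)\|_q$ is bounded and $\nabla w_k\to\nabla v$ weakly as measures.

The functions $|\sigma|\,d(\nabla w_k)-\sigma:\nabla w_k$ are nonnegative. Their integrals are bounded by a constant $C$, because $\int_\Omega\sigma:\nabla w_k=0$. Put $\Omega'=\Omega\cap\{|x|<\frac12,\ s\in I\}$. For every $\psi\in C_c(\Omega';[0,1])$ it follows that
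$$-\int\psi\,\sigma:\nabla w_k\le C .$$
On $\Omega'$ the field $\sigma$ is continuous and $\sigma:\nabla v=-\omega E$. Passing to the limit and letting $\psi\uparrow1$ gives $\int_{B_{1/2}}E\le C$. This is impossible, because $E\ge0$ is nonzero and homogeneous of degree less than $-n$. ∎

## 4. Proof of Theorem 2

Here $n=N-1\ge3$, $2p<n$ and $q>n$. For $x_1>0$ put $y=\bar x/x_1\in\mathbb R^{n-1}$ and write $y=(y_1,y')$. Let $\mathbf a$ be the first basis vector of $\mathbb R^{n-1}$. In this section, balls are centred at $0\in\mathbb R^{n-1}$, and functions supported in cones over bounded sets of $y$ are extended by zero.

**The domain.** Consider the notched balls and the pieces of a shell
$$P(c)=c\,\mathbf a+\big(B_{10}\setminus\{y_1\ge|y'|\}\big),\qquad R_\pm=\{1\le|y|\le2,\ \pm y_1\le\tfrac14\}.$$
Directly from the definitions,
$$B_3\subset P(3),\qquad B_{1/8}\cap P(-\tfrac14)=\emptyset,\qquad R_+\subset P(c)\subset B_{13}\quad\text{for }-\tfrac14\le c\le3 .$$
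Move $P(0)$ by a smooth path of similarities to obtain sets $P_s$, $|s|\le6$, as follows.

- On $[1,3]$, $P_s=P(c(s))$, where $-\frac14\le c\le3$, $c(1)=c(3)=3$ and $c(2)=-\frac14$.
- On $[3,6]$, $P_s=\kappa(s)P(3)$, where $\kappa\ge1$, $\kappa(3)=1$ and $\kappa=10$ on $[4,6]$.
- For $s\le-1$, $P_s=-P_{-s}$. This is the image of $P_{-s}$ under a half-turn in the $(y_1,y_2)$-plane.
- On $[-1,1]$, $P_s$ rotates about $0$ from $-P(3)$ to $P(3)$.

Let $\Omega=\{(x,s):|s|<6,\ 0<x_1<2,\ y\in P_s\}$. It is the image of $\{0<x_1<2,\ y\in P(0)\}\times(-6,6)$ under a smooth ambient diffeomorphism that is linear in $x$. That product is star-shaped with respect to a ball, hence Lipschitz. So $\Omega$ is Lipschitz [HMT].

**The cone and the field.** Let $e=(1,20\mathbf a)\in\mathbb R^n$. For $u=(X,U,V)\in\mathbb R^3$, define $\mathcal K$ by
$$\partial_eU\ge0,\qquad |\nabla_xX|\le\partial_eU+\partial_sV .$$
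Take $0\le\psi\in C_c^\infty(B_{1/8})$ with integral $1$. Put $S=\psi(y)x_1^{-n}x$, $\tau=|S|$ and $\ell=20x_1-x_2$. On $\Omega\cap\{|s|<2\}$ the function $\ell$ is comparable to $|x|$, so $\Lambda\ell^{1-n}\ge\tau$ there for some $\Lambda$. Define
$$\sigma:\nabla u=\mathbf 1_{\{|s|<1\}}\,S\cdot\nabla_xX-\mathbf 1_{\{|s|<2\}}\big(\tau\,\partial_sV+\Lambda\ell^{1-n}\partial_eU\big).$$
This expression is nonpositive on $\mathcal K$, and $|\sigma|\le C|x|^{1-n}\in L^{q'}(\Omega)$. We have $\operatorname{div}S=0$ and $\partial_e\ell=0$. Also, test functions vanish at $s=\pm2$ wherever $\tau\ne0$. So $\sigma$ is divergence free in $\Omega$, and (i) holds.

**The singular map.** Let $Z(x)=z(y)$, where $z\in C_c^\infty(B_2)$ equals $1$ near $\overline{B_1}$. Choose smooth $g_\pm\ge0$, homogeneous of degree $-1$ and supported in $\{x_1>0,\ y\in R_\pm\}$, with $g_++g_-\ge|\nabla Z|$. Take nonnegative $\omega\in C_c^\infty(-1,1)$ and $\omega_\pm\in C_c^\infty(\pm(4,5))$, each with integral $1$. Define $u^*$ by
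$$X=\omega Z,\qquad V=\sum_\pm g_\pm(x)\int_{-\infty}^s(\omega-\omega_\pm),\qquad U=\sum_\pm\omega_\pm(s)\int_0^\infty g_\pm(x-re)\,dr .$$
Then $\partial_eU=\sum_\pm\omega_\pm g_\pm\ge0$ and $\partial_eU+\partial_sV=\omega(g_++g_-)$. So $\nabla u^*\in\mathcal K$.

On $\operatorname{supp}g_\pm$, the distance $h$ to the line $\mathbb Re$ is comparable to $|x|$. Hence $U$ is bounded, and $|\nabla U|\le C/h$ on bounded sets. Also $|V|\le C/|x|$, and $|\nabla X|+|\nabla V|\le C|x|^{-2}$ on bounded sets. Since $2p<n$ and $p<n-1$, (F2) gives $u^*\in W^{1,p}_{\rm loc}$.

We have $R_\pm\subset P_s$ for $-1\le\pm s\le5$. The function $U$ vanishes unless $x_1>0$, $|y|\le20$ and $4<|s|<5$, and for such $s$ we have $P_s\supset B_{30}$. Thus (ii) holds with a cutoff $\chi=\chi(x_1)$ equal to $1$ for $x_1\le\frac12$ and to $0$ for $x_1\ge1$.

For small $\varepsilon$, the $U$- and $V$-components of $\varphi_\varepsilon$ vanish near the supports of their coefficients in $\sigma$. Since $Z=1$ near $\operatorname{supp}S$ and $dx=x_1^{n-1}dx_1\,dy$,
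$$\int_\Omega\sigma:\nabla\varphi_\varepsilon\longrightarrow\int\omega\,ds\int\psi\,dy\int_0^2(-\chi')\,dx_1=1 .$$
So (iii) holds, and Lemma 4 applies. ∎

## 5. Proof of Theorem 3

Write points of $\mathbb R^N$ as $(z,y)\in\mathbb C\times\mathbb R^{N-2}$, with
$$z=re^{i\theta},\qquad y=(\rho\cos\phi,\rho\sin\phi,y''),\qquad \zeta=(\rho-2,y'')\in\mathbb R^{N-3}.$$
Then $dy=\rho\,d\phi\,d\zeta$. Let
$$\Omega=\big\{|z-e^{i\phi}|^2+|\zeta|^{1/\gamma}<1\big\}=\big\{|\zeta|^{1/\gamma}<2r\cos(\phi-\theta)-r^2\big\}.$$
In the coordinates $(z-e^{i\phi},\zeta,\phi)$, this is the product of a bounded convex domain and a circle. So it has the stated regularity. It does not meet $\{z=0\}$, and its slice at a fixed $z$ has measure at most $Cr^{D-2}$. Hence
$$\int_\Omega r^{-a}<\infty\qquad\text{for }a<D. \tag{16}$$

For $u=(u_0,u')$ with values in $\mathbb C\times\mathbb C^{N-2}=\mathbb R^m$, set
$$A\nabla u=\partial_{\bar z}u_0+\operatorname{div}_yu',\qquad \mathcal L(u)=\int_\Omega z^{-k}A\nabla u .$$
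The assumption on $q$ says that $kq'<D$. So $|\mathcal L(u)|\le C\|A\nabla u\|_q$ by (16). In $\Omega$, the function $z^{-k}$ is holomorphic in $z$ and independent of $y$. Therefore $\mathcal L$ vanishes on $C_c^\infty(\Omega)$, and hence on $W_0^{1,q}(\Omega)$.

Take a smooth function $\eta$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R^{N-3}$ with integral $1$, supported in $\{|\phi|<\pi/3,\ |\zeta|<\frac12\}$. Put
$$\psi(z,y)=\rho^{-1}r^{2-D}\,\eta(\phi-\theta,\ r^{-\gamma}\zeta).$$
For $0<r\le\frac12$, the function $\psi(z,\cdot)$ has integral $1$ and is supported in the slice of $\Omega$ at $z$. Let $b_1=\partial_\phi$ and $b_2=\zeta\cdot\partial_\zeta$, viewed as vector fields in $y$. They are smooth near $\overline\Omega$. Differentiation gives
$$\partial_\theta\psi=-\operatorname{div}_y(\psi b_1),\qquad r\partial_r\psi=-\gamma\operatorname{div}_y(\psi b_2).$$
Since $\partial_{\bar z}=(2\bar z)^{-1}(r\partial_r+i\partial_\theta)$, the map
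$$u^*=z^{k-1}\psi\,\Big(1,\ \frac{\gamma b_2+ib_1}{2\bar z}\Big)$$
satisfies $A\nabla u^*=0$ in $\Omega$. Moreover $|u^*|/r+|\nabla u^*|\le Cr^{k-D-1}$. This bound is in $L^p(\Omega)$ by (16) and the assumption on $p$.

Let $\chi(r)$ be smooth, equal to $1$ near $0$ and to $0$ for $r\ge\frac12$. By (F1) and (F2), $v=\chi u^*\in W^{1,p}_0(\Omega)$. The function $A\nabla v=z^{k-1}\psi\,\partial_{\bar z}\chi$ is bounded, and
$$\mathcal L(v)=\int_{\mathbb C}z^{-1}\partial_{\bar z}\chi=\pi\int_0^\infty\chi'(r)\,dr=-\pi .$$
So $v$ is not in the closure of $C_c^\infty$.

Finally, $\varphi=(1-\chi)u^*$ is smooth on $\overline\Omega$, and $\mathcal L(\varphi)=\mathcal L(u^*)-\mathcal L(v)=\pi$. Hence $F\ge L(\pi/C)^q$ on $\varphi+W_0^{1,q}$. On the other hand, $u^*=\varphi+v\in\varphi+W_0^{1,p}$ has energy $\int_\Omega|\nabla u^*|^p$, which does not depend on $L$. For large $L$ this gives (3). ∎
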